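\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hk}{\mathrm{Hck}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\hG}{\widehat G}

\title{Discrete series packets of semisimple $p$-adic groups;\\ their internal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

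\begin{document}
\maketitle

\section{Introduction}

M{\oe}glin \cite{M} sorts the discrete series of a quasi-split classical or $GSpin$ group into packets, each of which carries one stable character. She attaches to each packet a morphism $\psi$ of $W_F\times SL_2$ into the $L$-group, and she counts its members. All of this is drawn from $GL(n)$ by twisted endoscopy. Langlands' conjectures ask for more, and for every group. The members of a packet should be labelled by irreducible representations of the centralizer $S_\psi$, and the labels should give the coefficients of the stable and endoscopic characters.

We construct such a labelling for every semisimple group $G$ over every $p$-adic field, with no condition on $p$. We partition the discrete series of the pure inner forms of $G$ into finite packets. A packet $\Pi$ has a parameter $\psi$ with finite centralizer. Its members correspond to the irreducible projective representations, with a fixed cocycle, of a subgroup $S_\Pi$ of $S_\psi$. The dimensions of these representations give the stable character and the ratios of formal degrees. Their characters give the endoscopic decomposition. Their tensor products give the discrete part of the cohomology of local shtuka spaces, with its Weil group action, by the formula that Kottwitz conjectured. This is Theorem \ref{main}. On the way, we lift the semisimple parameters of Fargues and Scholze to Langlands parameters, for every reductive group (Corollary \ref{allparam}).

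Fargues and Scholze \cite{FS} make perfect complexes on the stack $Z$ of parameters act on sheaves on $\mathrm{Bun}_G$. If $\psi$ is discrete and trivial on $SL_2$, then $BS_\psi$ is a connected component of $Z$, so $\Rep(S_\psi)$ acts \cite[X.2]{FS}. In that case Fu \cite{Fu} and Kazhdan and Varshavsky \cite{KV} obtained stable and endoscopic virtual characters from the character formula of \cite{HKW}. We use Fu's averaging argument, as does Hansen \cite{Ha} in proving that excursion operators are stable. For a general discrete $\psi$, the stack $BS_\psi$ is only an open piece of a singular stack, and $\Rep(S_\psi)$ has no evident action. Moreover, \cite{FS} does not show that the parameter of a discrete series comes from such a $\psi$. Results on this point have come from comparisons, for several families of classical groups \cite{DHKZ} and for supercuspidal representations of tame groups with $p$ large \cite{CF}. Over function fields, bounded lifts are constructed by global methods in \cite{GHS}.

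The proof has two parts. In the first (Sections 3 and 4) we show that the category of sheaves on $\mathrm{Bun}_G$ has a connection along $Z$. This means that every sheaf has an Atiyah class, subject to the Leibniz rule. The class comes from the derived Satake category. Its analogue over an algebraic curve goes back to \cite{BF} and is called the local Atiyah class in \cite{CW}. Beraldo's computation \cite{Be} suggests that it should define a connection. Commutators along the diagonal, of the kind we use, appear in \cite{LW,Li}.

In the second part (Sections 5 and 6) we choose a function $f$ on $Z$ and pass to the $2$-periodic category of matrix factorizations of $f$. As with Buchweitz's Herbrand difference, this preserves Euler characteristics, so discrete series survive. The connection confines the periodic category to the critical locus of $f$. For our choice of $f$, the critical equation says that the monodromy operator and the weight of Frobenius belong to an $\mathfrak{sl}_2$-triple. The critical locus is therefore $BS_\psi$. The periodic category is semisimple, its simple objects are the discrete series, and $\Rep(S_\psi)$ acts on it.

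This falls short of the full conjecture. We do not prove that $S_\Pi=S_\psi$, and we do not determine the cocycle. We do not prove that each discrete $\psi$ belongs to exactly one packet. Nor do we identify the stable characters of endoscopic groups from which our endoscopic characters are transferred.

\section{Notation and general properties}

\subsection{The groups and their parameters}\label{groups}

Let $F$ be a finite extension of $\mathbb Q_p$. Fix $\ell\neq p$ and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$. The group $G$ is connected and semisimple over $F$, except in this subsection, in the properties of parameters recalled in \ref{hecke}, and in Corollary \ref{allparam}, where it may be reductive. The Weil group acts on $\hG$ through a finite quotient $\Gamma$. We write $\g$ for the Lie algebra of $\hG$ and $\langle\,,\rangle$ for its Killing form.

For a Langlands parameter $\psi:W_F\times SL_2\to{}^LG$, put
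$$\psi^{ss}(w)=\psi\bigl(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\bigr).$$
We call $\psi$ a lift of $\psi^{ss}$. It is bounded if $\psi(W_F)$ is relatively compact in $\hG\rtimes\Gamma$. It is discrete if its centralizer $S_\psi$ is finite modulo the centre of $\hG$.

A semisimple parameter $\phi:W_F\to{}^LG$ has a unique polar decomposition
$$\phi(w)=\phi_e(w)|w|^{h/2},$$
where $\phi_e$ is bounded and $h\in\g$ is hyperbolic and fixed by $\phi_e$. Let $\fc$ be the reductive Lie algebra $\g^{\phi_e}$, and let $\fc_j$ be the $j$-eigenspace of $\mathrm{ad}\,h$ in $\fc$. The centralizer $H$ of $\phi$ has Lie algebra $\fc_0$.

\begin{lem}\label{unique}
Up to conjugacy, $\phi$ has at most one bounded lift. It has one exactly when $h$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ of $\fc$, possibly zero.
\end{lem}

By uniqueness of the polar decomposition, a bounded lift is the same thing as such a triple. For such a triple $[\fc_0,e]=\fc_2$. So $e$ lies in the unique open orbit of $H$ on $\fc_2$, and $e^-$ is determined by $e$ and $h$.

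\subsection{The representations}\label{reps}

We use three facts about smooth representations.

(1) For representations of finite length of a semisimple group, $\sum_k(-1)^k\dim\Ext^k(\pi,\pi')$ is the elliptic scalar product of their characters \cite{SS,Bz}.

(2) For two discrete series of a semisimple group, $\Ext^k(\pi,\pi')=0$ if $k>0$ \cite{Me}.

(3) For a reductive group, every irreducible representation is obtained from representations $\mathrm{Ind}_P\,\sigma$ with the same cuspidal support, $\sigma$ essentially square-integrable, by taking direct summands, extensions and cokernels of injections. This follows from the Langlands classification, by induction on the exponent.

\subsection{Hecke operators}\label{hecke}

The results recalled here are in \cite{FS}. The category $D_{\rm lis}(\mathrm{Bun}_G,\Lambda)$ is glued from the derived categories of the groups $G_b(F)$, $b\in B(G)$, by fully faithful functors $i_{b!}$. The open strata are those with $b$ basic, that is $b\in H^1(F,G)$. Call an object finite if it has finitely many nonzero stalks, each with total cohomology of finite length. Between finite objects, $\RHom$ has finite total dimension. We write $\chi(A,A')$ for its Euler characteristic.

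Put $D=\mathrm{Div}^1$; it is proper and cohomologically smooth of dimension one. For a finite set $I$, put $\cR_I=\Rep((\hG\rtimes\Gamma)^I)$. Geometric Satake gives a monoidal functor $V\mapsto\cS_V$ from $\cR_I$ to sheaves on the local Hecke stack $\Hk^I$. These sheaves are universally locally acyclic and relatively perverse over $D^I$. The functor is fully faithful and is functorial in $I$ (fusion) \cite[VI.9, VI.11]{FS}. The convolution category of $\Hk^I$ acts on sheaves on $\mathrm{Bun}_G\times D^I$. This gives Hecke operators $T_V$, which carry an action of $W_F^I$ and preserve finite objects \cite[IX.2]{FS}.

Each irreducible $\pi$ has a semisimple parameter $\phi_\pi$. For tori this is class field theory. It is compatible with products, with twisting by characters, and with restriction along homomorphisms that induce an isomorphism of adjoint groups \cite[IX.6]{FS}. It is compatible with normalized parabolic induction. The parameter of the sheaf $i_{b!}\pi$ is the image of $\phi_\pi$ in ${}^LG$, after a fixed real unramified twist which is trivial for $b$ basic \cite[IX.7]{FS}.

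Fix a semisimple parameter $\phi$. Let $\cC$ be the stable $\infty$-category of finite objects all of whose irreducible constituents $i_{b!}\pi$ have parameter $\phi$. Choose a sufficiently small open normal subgroup $P_0$ of wild inertia. Let $W\subset W_F/P_0$ be the dense discrete subgroup of \cite[VIII.1]{FS}, and put
$$X=Z^1(W,\hG)=\mathrm{Spec}\,R,\qquad Z=X/\hG .$$
Then $Z$ is the stack of maps from $BW$ to $B(\hG\rtimes\Gamma)$ over $B\Gamma$. Its shifted cotangent complex is the homology complex
$$L_Z:=\mathbb L_Z[1]=C_*(W,\g^*).$$
The groups $W$ and $W_F/P_0$ have the same cohomology with coefficients in finite-dimensional continuous representations \cite[VIII.2]{FS}.

The category $\Perf(Z)$ acts on $\cC$. We denote the action by $*$. A representation $V$ acts by $T_V$, and $R^{\hG}$ acts by excursion operators. The action comes from the following universal property \cite[X.1]{FS}.

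\medskip\noindent (U) \emph{Exact monoidal functors $\Perf(Z)\to\mathcal E$ are equivalent to families of exact $\Rep(\Gamma^I)$-linear monoidal functors $\cR_I\to\mathcal E^{BW^I}$, functorial in $I$.}

\medskip\noindent In \cite[Theorem X.1.1]{FS} this is stated when $\mathcal E$ is a category of endofunctors. The proof writes $BW$ as a sifted colimit of finite sets, and applies to any $\Lambda$-linear, idempotent complete, stable monoidal $\mathcal E$.

\subsection{Elliptic characters and the stable projection}\label{elliptic}

Consider the strongly regular elliptic conjugacy classes of all the groups $G_b(F)$, $b\in H^1(F,G)$. Those that are stably conjugate to a given element, with centralizer $T$, form a torsor under the finite group $H^1(F,T)$. This group is the group of Galois coinvariants of $X_*(T)$, and it maps onto the group $H^1(F,G)$. Let $\st$ be the operator of averaging over these torsors. It is an orthogonal projection for the sum $(\,,)$ of the elliptic scalar products.

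For a representation $\pi$ of $G_b(F)$, let $\theta_\pi$ be $(-1)^{\mathrm{rk}_FG_b}$ times the restriction of its character to these classes, extended by zero. For a finite sheaf $A$, let $\theta_A$ be the corresponding alternating sum over the basic stalks. With a suitable orientation of the torsors, \cite[Theorem 6.5.2]{HKW} says that $\theta_{T_VA}=T_V\theta_A$ when $A$ is extended by zero from the basic strata, where
$$(T_V\theta)(g)=\sum_{\lambda\in X_*(T)}\dim V[\lambda]\;\theta(\lambda\cdot g).\eqno(1)$$
The version for $i_{b!}$ is also in \cite{Fu}. The sign $(-1)^{\langle2\rho,\mu\rangle}$ of \cite{HKW} is the ratio of the Kottwitz signs of the two inner forms, and we have absorbed it in $\theta_\pi$. For two such objects, \ref{reps}(1) gives
$$\chi(A',T_VA)=(\theta_{A'},T_V\theta_A).\eqno(2)$$

The characters of $H^1(F,T)$ are the Galois-fixed elements $\kappa$ of $\widehat T$. On the $\kappa$-component of a function, (1) is multiplication by $\tr(\kappa\,|\,V)$.

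Fix a faithful representation $V_0$ of $\hG$ which contains the trivial representation, and put $V_n=V_0^{\otimes n}$. Every $\kappa\neq1$ in a compact subgroup of $\hG$ satisfies
$$|\tr(\kappa\,|\,V_0)|<\dim V_0.\eqno(3)$$
Normalize formal degrees $d(\pi)$ so that the Steinberg representation of each $G_b(F)$ has degree $1$.

\begin{prop}\label{degree}
(i) For $A$ as above, $\chi(A,T_{V_n}A)/\dim V_n$ tends to $\|\st\,\theta_A\|^2$.

(ii) There is a linear form $\partial$ on elliptic characters which factors through $\st$, and which satisfies $\partial\theta_\pi=d(\pi)$ for every discrete series $\pi$. In particular $\st\,\theta_\pi\neq0$, and $\partial\circ T_V=(\dim V)\,\partial$.
\end{prop}

By (3), $T_{V_n}\theta/\dim V_n$ tends pointwise to $\st\,\theta$. So (i) follows from (2) and dominated convergence. This is Fu's argument.

For (ii) we follow the argument of Waldspurger given in \cite[2.4]{M}. Fix a regular elliptic element $Y$ of the Lie algebra of $G$. By the local character expansion, $(\st\,\theta)(\exp t^2Y)$ is a polynomial in $|t|^{-1}$ for small $t$. Let $\partial\theta$ be $|H^1(F,G)|$ times its constant term. For a discrete series of $G_b(F)$, the coefficient of the zero orbit is $(-1)^{\mathrm{rk}_FG_b}d(\pi)$, by \cite{Ro} applied to a pseudo-coefficient \cite{Ka}. The proportion of each torsor that lies in $G_b(F)$ is $|H^1(F,G)|^{-1}$. This gives $\partial\theta_\pi=d(\pi)$. Finally $\st\circ T_V=(\dim V)\,\st$.

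\section{A commutation relation on the local Hecke stack}

In this section we compute with \'etale $\mathbb Z_\ell$-sheaves and then extend scalars to $\Lambda$. There is a distinguished leg $x_0$. The twist $(1)$ always refers to the roots of unity of the untilt at $x_0$. It is thus the cyclotomic character of the copy of $W_F$ indexed by $0$.

\subsection{The class of the diagonal}\label{diagonal}

On $D^2$ consider the line bundle $\cO(x_1)|_{x_0}$, which lives on the untilt at $x_0$. Its canonical section vanishes exactly on the diagonal $\Delta$. It therefore has a Chern class in $H^2_\Delta(D^2,\Lambda(1))$.

This class is not zero. To see this, fix a geometric point $x_0$, with untilt $C$. Then $D=(H^0(\cO(1))\smallsetminus0)/F^\times$, and the section is the evaluation $H^0(\cO(1))\to\mathbb A^1_C$. This map is a torsor under $F$ \cite[II.2]{FS}, hence locally a pro-$p$ covering. So the class of the origin of $\mathbb A^1$ has nonzero pullback near every point of the kernel.

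Since $D$ is smooth, this class trivializes $\Delta^!\Lambda(1)[2]$. It thus identifies the dualizing complex of $D$ with $\Lambda(1)[2]$. Since $D$ is proper, the class of a point is nonzero. Hence
$$c_1\bigl(\cO(x_1)|_{x_0}\bigr)\neq0\quad\text{in }H^2(D^2,\Lambda(1)).\eqno(1)$$

\subsection{Extensions in low degree}

\begin{lem}\label{low}
Let $U$ be a representation of $\hG\rtimes\Gamma$ with $U^{\hG}=0$, and let $V,V'\in\cR_I$.

(i) On $\Hk^{0\sqcup I}$ we have $\Ext^k(\cS_{1\boxtimes V},\cS_{U\boxtimes V'}(1))=0$ for $k<2$.

(ii) If $I=\{1\}$, the Gysin map of the diagonal
$$\gamma:\Hom_{\hG\rtimes\Gamma}(V,U\otimes V')\longrightarrow\Ext^2(\cS_{1\boxtimes V},\cS_{U\boxtimes V'}(1))$$
is injective. Its image consists of the classes that vanish away from the diagonal.
\end{lem}

Over the open set where $x_0$ differs from all the $x_i$, the Hecke stack is a product and both sheaves are exterior products. The costalk of $\cS_U$ along the unit section lies in degrees $>0$, because $U^{\hG}=0$. It lies in even degrees, by parity vanishing on the Witt vector Grassmannian \cite{Zh} and the comparison \cite[VI.6.7]{FS}. Relatively perverse sheaves have no negative extensions. So over this open set the extension groups vanish in degrees $<2$.

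Stratify the complement by partial diagonals. By universal local acyclicity, the $!$-restriction of $\cS_{U\boxtimes V'}$ over a stratum of codimension $r\geq1$ is its $*$-restriction, twisted by a local system of rank one and shifted by $[-2r]$. That stratum therefore contributes only in degrees $\geq2r$. This proves (i).

For $I=\{1\}$, the group $\Ext^2$ with supports in the diagonal is $\Hom(\cS_V,\cS_{U\otimes V'})$, by \ref{diagonal} and fusion. The exact sequence with supports gives (ii).

\subsection{The class $\alpha$}

Let $\beta\in\Ext^2(\cS_U,\cS_{U'}(1))$ be a class at the leg $x_0$, and let $V$ be a representation at the leg $x_1$. Fusion identifies the two orders of convolution, so we can form
$$[\beta,V]=\beta*\cS_V-\cS_V*\beta\ \in\ \Ext^2(\cS_{U\boxtimes V},\cS_{U'\boxtimes V}(1)).$$
Write $\mathrm{co}_V:V\to\g^*\otimes V$ for the map given by the action of $\g$.

\begin{prop}\label{alpha}
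There is a class $\alpha\in\Ext^2(\cS_1,\cS_{\g^*}(1))$ such that $[\alpha,V]=\gamma(\mathrm{co}_V)$ for every $V$.
\end{prop}

Satake sheaves, convolution and fusion are compatible with pullback from the adjoint group. A pure inner twist does not change the Hecke stack. So we may assume that $G$ is adjoint and quasi-split.

First let $\beta\in\Ext^2(\cS_1,\cS_U(1))$ with $U^{\hG}=0$. Away from the diagonal, both terms of $[\beta,V]$ equal $\beta\boxtimes1$. By Lemma \ref{low}, $[\beta,V]=\gamma(\delta_V)$ for a unique $\delta_V:V\to U\otimes V$. By uniqueness, $\delta_V$ is natural in $V$, and $\delta_{V\otimes V'}=\delta_V\otimes1+1\otimes\delta_{V'}$. Tannaka duality gives an equivariant map $a_\beta:\g^*\to U$ with
$$\delta_V=(a_\beta\otimes1)\circ\mathrm{co}_V .$$
Now $\g^*$ is the sum of pairwise nonisomorphic irreducible representations $\g_j^*$ of $\hG\rtimes\Gamma$, one for each $F$-simple factor of $G$. It suffices to find, for each $j$, a class $\beta$ with $a_\beta\neq0$ on $\g_j^*$. We then compose it with a retraction $U\to\g_j^*$ and sum over $j$.

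Let $\mu$ be the sum of the positive coroots of the $j$-th factor. It is defined over $F$. Let $V$ be the representation of $\hG\rtimes\Gamma$ of highest weight $\mu$. A line bundle $\mathcal M$ near $x_0$ gives the modification from $\mu(\mathcal M)$ to $\mu(\mathcal M(x_0))$. This defines a map $m:BL^+\mathbb G_m\to\Hk_{\leq\mu}$ over $D$. We claim that there is a class $c\in H^2(\Hk_{\leq\mu},\Lambda(1))$ such that
$$m^*c=c_1(\mathcal M|_{x_0})+c',\qquad c'\in H^2(D,\Lambda(1)).\eqno(1)$$

Over a geometric point of $D$ we may compute on the Witt vector Grassmannian \cite[VI.6.7]{FS}. Consider one geometrically simple factor on which $\mu\neq0$. Its Schubert variety is paved by Iwahori orbits, and exactly one of them has dimension one. So $H^1=0$, and $H^2$ is a line, spanned by an ample class \cite{BS}. Since $G$ is semisimple, the equivariant cohomology is the same in these degrees.

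The torus $\mu(\mathbb G_m)$ acts on this variety with isolated fixed points, and the point indexed by $\mu$ is the source or the sink. The weight of an ample bundle there is strictly extremal. Its weight at the unit point is zero. Hence $m^*$ is nonzero on our line.

Normalize a generator of each of these lines by its image under $m^*$. The Weil group permutes the generators, so their mean is invariant. As $H^3(D,\Lambda(1))=0$, the Leray spectral sequence lifts it to a class $c$ satisfying (1).

Let $c_V\in\Ext^2(\cS_V,\cS_V(1))$ be multiplication by $c$. Consider the section $z$ of $\Hk^{\{0,1\}}\to D^2$ given by the modification from the trivial bundle to $\mu(\cO(x_0+x_1))$. In every fibre it lies in the open Schubert cell. So $z^*\cS_{V\boxtimes V}$ is invertible, and both convolution maps are isomorphisms over $z$. In one order of convolution the modification at $x_0$ is $m(\cO)$. In the other it is $m(\cO(x_1))$. By (1) and \ref{diagonal}(1),
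$$z^*[c_V,V]=\pm\,c_1\bigl(\cO(x_1)|_{x_0}\bigr)\neq0 .$$

Let $\beta\in\Ext^2(\cS_1,\cS_{V\otimes V^*}(1))$ be adjoint to $c_V$. Evaluation and coevaluation commute with fusion, so $[\beta,V]\neq0$. The component of $\beta$ in the trivial summand of $V\otimes V^*$ lies in $H^2(BL^+G,\Lambda(1))=H^2(D,\Lambda(1))$. It comes from the base, so it commutes with $\cS_V$. The complementary component therefore has a nonzero commutator with $V$. Only the $j$-th factor acts on $V$, so this is the class we wanted.

\section{The connection}

\subsection{Definition}\label{defconn}

Let $Y$ be the quotient of an affine derived scheme of finite presentation by a reductive group. The complex $L_Y=\mathbb L_Y[1]$ is perfect and connective. Put
$$Y^+=\mathrm{Spec}_Y(\cO\oplus L_Y),$$
with projection $r:Y^+\to Y$. The automorphisms of $r$ that are trivial on $Y$ form the space $\mathrm{Map}(\mathbb L_Y,\mathbb L_Y)$. The identity of $\mathbb L_Y$ thus gives a monoidal automorphism $1+\at$ of $r^*$. Here $\at_K:K\to L_Y\otimes K$ is the Atiyah class. This construction is functorial in $Y$. On a classifying stack, $\at_V$ is $\mathrm{co}_V$; we fix signs by this convention.

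Let $\mathcal M$ be a module category over $\Perf(Y)$. A \emph{connection} on $\mathcal M$ is an automorphism of the morphism of pairs
$$r^*:(\Perf(Y),\mathcal M)\longrightarrow(\Perf(Y^+),\ \Perf(Y^+)\otimes_{\Perf(Y)}\mathcal M),$$
trivialized along $Y\subset Y^+$, which is $1+\at$ on the first component. Concretely, it is a natural transformation $\alpha_A:A\to L_Y*A$ together with coherent homotopies
$$\alpha_{K*A}-K*\alpha_A\simeq\at_K*A,\qquad K\in\Perf(Y).\eqno(1)$$

Connections pull back. For $Y'\to Y$, tensor the given automorphism with the automorphism $1+\at$ of $Y'$. The same holds for ind-completed categories.

\subsection{Existence}

\begin{thm}\label{connection}
The category $\cC$ has a connection along $Z$.
\end{thm}

For $K=V$, the rule \ref{defconn}(1) will be Proposition \ref{alpha} integrated over $x_0$. The point of the proof is that Lemma \ref{low}(i) supplies all higher homotopies.

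Call \emph{coefficient system} a family, functorial in $I$, of split square-zero extensions $\cR_I\ltimes E_I$ of the $\Rep(\Gamma^I)$-linear monoidal categories $\cR_I$. Such an extension has the objects of $\cR_I$ and has mapping complexes $\Hom(V,V')\oplus E_I(V,V')$. In other words, $E_I$ is a bifunctor with commuting left and right multiplications by objects of $\cR_I$.

A \emph{derivation} with values in $E$ is a monoidal automorphism $1+\delta$ of the inclusion $\cR_I\to\cR_I\ltimes E_I$, linear over $\Rep(\Gamma^I)$ and functorial in $I$. An element $\alpha\in E_\emptyset(1,1)$ defines an inner derivation $[\alpha,-]$, namely conjugation by the automorphism $1+\alpha$ of the unit object.

Derivations form a space, functorial in $E$, which is a limit of the spaces underlying the complexes $E_I(V,V')$. If these complexes have no negative cohomology, this space is discrete. A derivation is then determined by the classes $\delta_V\in H^0E_I(V,V)$. Since exterior products generate $\cR_I$, it is even determined by those with $|I|=1$.

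We use four coefficient systems:
\begin{align*}
E^\Delta_I(V,V')&=\textstyle\bigoplus_{i\in I}\Hom_{\cR_I}(V,\g_i^*\otimes V'),\\
E^{\rm loc}_I(V,V')&=\RHom(\cS_{1\boxtimes V},\cS_{\g^*\boxtimes V'}(1)[2]),\\
E^Z_I(V,V')&=\RHom_Z(V,L_Z\otimes V')^{hW^I},\\
E^{\cC}_I(V,V')&=\RHom_{\mathrm{End}(\cC)}(T_V,L_Z*T_{V'})^{hW^I}.
\end{align*}
Here $\g_i^*$ is the coadjoint representation of the $i$-th copy of $\hG\rtimes\Gamma$.

The last three come from a single construction. One forms the complex of morphisms from $1\boxtimes V$ to $\g^*\boxtimes V'$, as a sheaf on $D^{0\sqcup I}$ or on $BW^{0\sqcup I}$. One then takes homology in the variable $0$ and cohomology in the other variables. For $E^Z$ and $E^\cC$ this description is the formula for $L_Z$ in \ref{hecke}. For $E^{\rm loc}$ we pass to solid sheaves by the fully faithful monoidal functor $K\mapsto\mathbb D(K)^\vee$ of \cite[VII.4, VII.5]{FS}. Homology along $D$ is then cohomology with the twist $(1)[2]$, by \ref{diagonal} and \cite[VII.3.5]{FS}.

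This construction always receives a map from $E^\Delta$. Indeed, by fusion, a morphism $V\to\g_i^*\otimes V'$ gives a section of the sheaf of morphisms over $x_0=x_i$. The restriction of any sheaf to a section of a projection maps canonically to its homology along that projection. For $E^{\rm loc}$ the resulting map is the Gysin map $\gamma$, since the solid dual of $\Delta_*$ is $\Delta_\natural$ \cite[VII.4.3]{FS}.

The construction, together with its map from $E^\Delta$, is functorial in the family of monoidal categories to which it is applied. We apply this functoriality to the action of $\Perf(Z)$ on $\cC$, and to the action of the local Hecke categories on $\mathrm{Bun}_G\times D^{0\sqcup I}$. On objects of $\cC$, the sheaves of morphisms on $D^{0\sqcup I}$ come from finite-dimensional complexes of continuous representations of $(W_F/P_0)^{0\sqcup I}$. So the canonical comparison maps identify their homology and cohomology with those of the corresponding powers of $W$. We obtain a commutative square of coefficient systems
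$$\begin{array}{ccc}E^\Delta&\longrightarrow&E^{\rm loc}\\ \downarrow&&\downarrow\\ E^Z&\longrightarrow&E^\cC.\end{array}$$

The system $E^\Delta$ has the derivation $\mathrm{co}$, given by the actions of the copies of $\g$. Its image in $E^Z$ is $\at$, by functoriality of the Atiyah class for the evaluation maps $Z\times BW^I\to B(\hG\rtimes\Gamma)^I$.

By Lemma \ref{low}(i), $E^{\rm loc}$ has no negative cohomology. So Proposition \ref{alpha} shows that the image of $\mathrm{co}$ in $E^{\rm loc}$ equals $[\alpha,-]$ as a derivation. Denote again by $\alpha:\mathrm{id}\to L_Z*\mathrm{id}$ the image of $\alpha$ in $E^\cC_\emptyset(1,1)$. The square gives a homotopy $[\alpha,-]\simeq\at$ of derivations with values in $E^\cC$.

Both sides are restrictions of derivations of $\Perf(Z)$ with values in the bifunctor
$$(K,K')\longmapsto\RHom_{\mathrm{End}(\cC)}(K*-,\ L_Z*K'*-).$$
Apply (U) to the stable idempotent completion of the corresponding square-zero extension of $\Perf(Z)$. The homotopy extends to $\Perf(Z)$, and this is \ref{defconn}(1) with its coherences.

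\subsection{Restriction to a hypersurface}\label{hyper}

Let $f\in R^{\hG}$ vanish at $\phi$. Let $Z_0\subset Z$ be its derived zero locus, with structure sheaf $B$. Let $\cC_0$ be the category of $B$-modules in $\cC$.

We recall the formalism of matrix factorizations (see \cite{Pr}). The category $\cC_0$ is linear over $\Lambda[u]$, with $u$ in degree $2$, and this structure commutes with the action of $\Perf(Z)$. The operator $u$ is the relative Atiyah class of $Z_0\to Z$. It is the last arrow in the triangle
$$A[1]\to B*A\to A\to A[2].$$
So, writing $\RHom_0$ for morphisms in $\cC_0$, there is a triangle
$$\RHom_0(A,A')[-2]\xrightarrow{\,u\,}\RHom_0(A,A')\longrightarrow\RHom(A,A').\eqno(1)$$
The complex $\RHom_0(A,A')$ has a complete filtration with quotients $\RHom(A,A')[-2k]$, $k\geq0$. Its cohomology is therefore bounded below and, by (1), finitely generated over $\Lambda[u]$.

The \emph{periodic category} $\cP$ is the idempotent completion of $\cC_0[u^{-1}]$. Its spaces of morphisms have finite dimension. The torsion of a graded $\Lambda[u]$-module contributes nothing to the Euler characteristic in (1). Hence
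$$\chi(A,A')=\dim\Hom_\cP(A,A')-\dim\Hom_\cP(A,A'[1]).\eqno(2)$$
The same identity holds for the trace of any endomorphism of $A'$ in $\cC_0$.

Since $B$ is obtained by base change from $\Lambda[f]\to\Lambda$, the $B$-modules in the derived category of $G_b(F)$ inherit its $t$-structure. The heart consists of the representations killed by $f$. In particular every irreducible $i_{b!}\pi$ in $\cC$ is canonically an object of $\cC_0$.

For $A\in\cC_0$, let $\cA$ be its algebra of internal endomorphisms on $Z_0$. It is defined by $\RHom(K,\cA)=\RHom_0(K*A,A)$ for $K\in\Perf(Z_0)$. We also view it as a $\hG$-equivariant dg algebra over $R[u]$, so that
$$(V\otimes H^k\cA)^{\hG}=H^k\RHom_0(A,T_VA).\eqno(3)$$
For a point $y$ of $X$, write $\cA_y$ for the derived fibre $\cA\otimes_Rk(y)$.

\begin{prop}\label{two}
(i) The class $u\cdot df$ is zero in $H^2(\cA\otimes_R\mathbb L_X)$.

(ii) Let $y\in X(\Lambda)$ satisfy $f(y)=0$, and suppose that its stabilizer $S$ is reductive, with Lie algebra $\fs$. There is an $S$-equivariant linear map $\nu:\fs\to H^0(\cA_y)$ such that every $x\in\fs$ acts on $H^*(\cA_y)$ by the commutator with $\nu(x)$.
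\end{prop}

Pull the connection back to $Z_0$. This gives $\alpha^0_A:A\to L_{Z_0}*A$ on $B$-modules in $\mathrm{Ind}\,\cC$, and in particular on $\cC_0$. There is a triangle
$$L_Z|_{Z_0}\longrightarrow L_{Z_0}\longrightarrow B[2]\xrightarrow{\,df\,}L_Z|_{Z_0}[1].$$
Over the closed substack $\mathrm{Spec}(B\oplus B[2])$ of $Z_0^+$, the map to $Z^+$ factors through $Z$. There the original connection is trivial, and only the relative Atiyah class remains. So the composite of $\alpha_A^0$ with $L_{Z_0}\to B[2]$ is $\pm u$. Its further composite with $df$ is zero. Applying $\mathbb L_Z|_X\to\mathbb L_X$ gives (i).

For (ii), consider the evaluation $ev:\cA*A\to A$ in $\mathrm{Ind}\,\cC_0$. Naturality of $\alpha^0$ and the Leibniz rule give
$$\alpha^0_A\circ ev=(L_{Z_0}*ev)\circ(\at_\cA*A+\cA*\alpha^0_A).$$
By the adjunction that defines $\cA$, this says that $\at_\cA$ is the commutator with the section $\alpha_A^0$ of $L_{Z_0}\otimes\cA$.

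Atiyah classes are functorial, so this remains true after pullback to
$$Z_0\times_ZBS=BS\times\mathrm{Spec}(\Lambda\otimes^L_{\Lambda[f]}\Lambda).$$
The pullback of $\cA$ has underlying complex $\cA_y$. The shifted cotangent complex of this product has $\fs^*$ as a direct summand. The corresponding component of the Atiyah class is the action of $\fs$. The corresponding component of $\alpha^0_A$ is the map $\nu$.

\section{Langlands morphism of a discrete series}

\subsection{Choice of the function}\label{function}

We identify $X$ with a scheme of Weil--Deligne pairs $(\varphi,N)$ \cite[VIII.2]{FS}. If $\phi$ has a bounded lift $\psi$, let $e$ be as in Lemma \ref{unique}, and let $\Omega\subset X$ be the orbit of $y_0=(\phi,e)$. Then $\Omega=\hG/S_\psi$, and $S_\psi$ is reductive. Otherwise put $\Omega=\emptyset$.

\begin{lem}\label{morse}
There is a function $f\in R^{\hG}$, vanishing at $\phi$, with the following properties.

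(i) If $y\in X$ has semisimplification $\phi$ and $df(y)=0$, then $y\in\Omega$.

(ii) The orbit $\Omega$ has a smooth invariant open neighbourhood in which it is the scheme of zeros of $df$.

(iii) For $x\in\fc_0$, the derivative of $f$ along the family $w\mapsto\exp(t\,v(w)x)\phi(w)$ at $t=0$ is $\langle h,x\rangle$. Here $v:W_F\to\mathbb Z$ is the degree.
\end{lem}

The scheme of the $\varphi$ is smooth, and the orbit of $\phi$ in it is closed, with normal space $\fc_0$. So the map $g\mapsto(w\mapsto g^{v(w)}\phi(w))$, defined on $H$, is a Luna slice at $\phi$. Write $g=\exp x$. The completion of $X$ along the fibre over $\phi$ is then $\hG\times^H\Sigma$, where
$$\Sigma=\{(x,N)\in\fc_0\times\fc_2:[x,N]=0\}$$
is completed along the locus where $x$ is nilpotent. Put
$$f_0(x)=\langle h,x\rangle+\tfrac12\langle x,x\rangle.$$
This function is $H$-invariant. Choose an invariant function $f$ of $\varphi$ that is congruent to $f_0$ modulo the cube of the maximal ideal of the ring of invariants. Then (iii) holds, and it suffices to check (i) and (ii) for $f_0$. By constructibility it suffices to check (i) at closed points.

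Suppose that $df_0$ vanishes at $(x,N)$, with $x$ nilpotent. Every $x'\in\fc_0$ that commutes with $N$ gives a tangent vector $(x',0)$. So $h+x$ is orthogonal to the kernel of $\mathrm{ad}\,N$ on $\fc_0$. This means that
$$h+x\in[N,\fc_{-2}].$$
Moreover $[h+x,N]=2N$. By Morozov's lemma, $(N,h+x)$ extends to an $\mathfrak{sl}_2$-triple of $\fc$, possibly zero. In particular $h+x$ is semisimple. As $x$ is nilpotent and commutes with $h$, we get $x=0$. Now (i) follows from Lemma \ref{unique}.

Over the open orbit of $e$, the scheme $\Sigma$ is the vector bundle $H\times^{S_\psi}\fs$, where $\fs$ is the Lie algebra of $S_\psi$. Since $h=[e,e^-]$ is orthogonal to $\fs$, the function $f_0$ is the nondegenerate quadratic form $\frac12\langle x,x\rangle$ on $\fs$. This proves (ii).

We use this function $f$ from now on.

\subsection{Support of the periodic category}\label{support}

For $A\in\cC_0$, put $\cA^t=\cA[u^{-1}]$.

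\begin{prop}\label{supp}
(i) We have $\cA^t_y=0$ for every point $y\notin\Omega$. In particular $\cP=0$ if $\phi$ has no bounded lift.

(ii) Suppose that $\phi$ has a bounded lift $\psi$, and put $S=S_\psi$. Then each $H^k(\cA^t_{y_0})$ has finite multiplicities as a representation of $S$, and
$$\dim\Hom_\cP(A,T_VA[k])\leq\dim\bigl(V\otimes H^k(\cA^t_{y_0})\bigr)^S.$$
\end{prop}

The maximal ideal of $\phi$ in $R^{\hG}$ acts locally nilpotently on $H^*\cA$, by \ref{hyper}(1) and \ref{hyper}(3). So $\cA^t_y=0$ unless $y$ lies over $\phi$. If $y$ lies over $\phi$ but not in $\Omega$, then $df(y)\neq0$. Proposition \ref{two}(i) then gives $u=0$ in $H^2(\cA_y)$, so again $\cA^t_y=0$. A complex over a noetherian ring is zero if all its derived fibres are zero \cite{Ne}. This proves (i).

Let $j:X'\to X$ be the neighbourhood of Lemma \ref{morse}(ii). The same criterion shows that $\cA^t=Rj_*j^*\cA^t$.

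Locally on $X'$, the ideal of $\Omega$ is generated by a regular sequence of functions $\xi(f)$, where $\xi$ is a vector field. Contracting Proposition \ref{two}(i) with $\xi$ gives $u\,\xi(f)=0$ in the cohomology of the algebra $\cA$. So $\xi(f)$ kills the cohomology of $\cA^t\otimes K$ for every complex $K$.

In particular the cohomology sheaves of $j^*\cA^t$ are equivariant quasi-coherent sheaves on the affine variety $\Omega$. They correspond to representations $N_k$ of $S$. By \ref{hyper}(3),
$$\Hom_\cP(A,T_VA[k])=(V\otimes N_k)^S .$$
Every irreducible representation of $S$ occurs in some $V$, so $N_k$ has finite multiplicities. The Koszul spectral sequence has terms $N_*\otimes\bigwedge^*\fs^*$ and converges to $H^*(\cA^t_{y_0})$. So each $H^k(\cA^t_{y_0})$ has finite multiplicities as well.

Finally, take successively the cones of the functions $\xi(f)$ of our regular sequence. Each acts by zero on the cohomology of the preceding cone, so each step is injective on cohomology. Hence $N_k$ injects into $H^k(\cA^t_{y_0})$. This proves (ii).

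\subsection{Finiteness of the centralizer}

\begin{thm}\label{discrete}
Let $\theta$ be an integral combination of functions $\theta_\pi$, where the $\pi$ are irreducible with parameter $\phi$. If $\st\,\theta\neq0$, then $\phi$ has a bounded lift $\psi$, and $S_\psi$ is finite.
\end{thm}

Write $\theta=\theta_A$, where $A\in\cC_0$ is a direct sum of shifts of objects $i_{b!}\pi$ with $b$ basic. By Proposition \ref{degree}(i),
$$\lim_n\ \chi(A,T_{V_n}A)/\dim V_n>0.\eqno(1)$$
By \ref{hyper}(2), $\cP\neq0$, so $\psi$ exists. Put $S=S_\psi$ and $\mathcal N=H^0(\cA^t_{y_0})\oplus H^1(\cA^t_{y_0})$. Proposition \ref{supp} gives
$$|\chi(A,T_VA)|\leq\dim(V\otimes\mathcal N)^{S^\circ}.\eqno(2)$$

The map $\nu$ of Proposition \ref{two}(ii) is equivariant, so $[\nu(x),\nu(x')]=\nu([x,x'])$. It therefore makes $\mathcal N$ a bimodule over $U(\fs)$. The adjoint action is the given action of $S^\circ$, which has finite multiplicities. The centre of $U(\fs)$ maps to the algebra $H^0(\cA^t_{y_0})^{S^\circ}$, which has finite dimension. So an ideal of finite codimension in the centre kills $\mathcal N$ on both sides.

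Thus $\mathcal N$ is an admissible Harish-Chandra module for the complex group $S^\circ$, with finitely many infinitesimal characters. By Harish-Chandra's theorems it has finite length, and each simple subquotient is a subquotient of a principal series \cite[Chapters 3 and 4]{Wa}. Let $T_S$ be a maximal torus of $S^\circ$. Under the adjoint action, a principal series is induced from a character of $T_S$. So there are characters $\mu_1,\dots,\mu_r$ of $T_S$ such that, for every $V$,
$$\dim(V\otimes\mathcal N)^{S^\circ}\leq\sum_i\dim V[\mu_i].\eqno(3)$$

Suppose that $T_S\neq1$. Integrating over its maximal compact subgroup,
$$\frac{\dim V_n[\mu_i]}{\dim V_n}=\int\Bigl(\frac{\tr(t\,|\,V_0)}{\dim V_0}\Bigr)^n\mu_i(t)^{-1}\,dt .$$
This tends to $0$ by \ref{elliptic}(3), which contradicts (1), (2) and (3). So the reductive group $S^\circ$ is trivial.

\subsection{Conclusion}

\begin{cor}\label{allparam}
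Let $G$ be any connected reductive group over $F$. There is a unique map $\pi\mapsto\psi_\pi$ from irreducible representations to Langlands parameters which lifts $\pi\mapsto\phi_\pi$, sends tempered representations to bounded parameters, and is compatible with the Langlands classification. The representation $\pi$ is essentially square-integrable if and only if $\psi_\pi$ is discrete.
\end{cor}

Let $\pi$ be square-integrable, with unitary central character. Restrict it along $Z(G)^\circ\times G_{\rm sc}\to G$. On $Z(G)^\circ$ we get a unitary character, so the central component of $h$ is zero. On $G_{\rm sc}$ we get discrete series, to which Proposition \ref{degree}(ii) and Theorem \ref{discrete} apply. The resulting triple lies in $[\g,\g]$, and it gives a bounded discrete lift of $\phi_\pi$.

A tempered $\pi$ is a summand of $\mathrm{Ind}_P\,\sigma$, with $\sigma$ a discrete series of a Levi subgroup $M$. The image of $\psi_\sigma$ is a bounded lift of $\phi_\pi$, and it is unique by Lemma \ref{unique}. If $M\neq G$, it is not discrete. The Langlands classification now defines $\psi_\pi$ for every $\pi$. The parameter of a Langlands quotient attached to a proper Levi subgroup factors through that subgroup, so it is not discrete either.

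\medskip
The next statement answers, for semisimple groups, the question raised in \cite[Remarque 2]{M}.

\begin{cor}
Let $\theta$ be a combination of the elliptic characters of the constituents of $\mathrm{Ind}_P\,\sigma$, where $P$ is proper and $\sigma$ is a unitary discrete series. Then $\st\,\theta=0$.
\end{cor}

Each constituent has a bounded parameter with infinite centralizer. Apply Theorem \ref{discrete} and Lemma \ref{unique} to it.

\section{The packets and their internal structure}

In this section $\psi$ is a discrete parameter of the semisimple group $G$. It is then bounded. Put $\phi=\psi^{ss}$ and $S=S_\psi$. Let $\Pi_\psi$ be the set of discrete series with parameter $\psi$ of all the groups $G_b(F)$, $b\in H^1(F,G)$. We write $\pi$ also for the object $i_{b!}\pi$ of $\cP$.

\subsection{The periodic category of a discrete parameter}

\begin{prop}\label{semisimple}
(i) The action of $\Perf(Z)$ on $\cP$ factors through restriction to $\Perf(BS)$. In particular $\Rep(S)$ acts on $\cP$.

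(ii) Every object of $\cP$ is a finite direct sum of objects $\pi$ and $\pi[1]$, with $\pi\in\Pi_\psi$. These objects have only scalar endomorphisms, and there are no other nonzero morphisms between them.
\end{prop}

Since $\fs=0$, the orbit $\Omega$ is open in $X$. So $BS$ is open in $Z$. Suppose that $K\in\Perf(Z)$ vanishes on $BS$. By Proposition \ref{supp}(i), all fibres of $\cA^t\otimes K\otimes K^\vee$ vanish, so this complex is zero. Hence $K*A=0$ in $\cP$. By Thomason's localization theorem for quotient stacks \cite{HR}, $\Perf(BS)$ is the idempotent completion of the quotient of $\Perf(Z)$ by these complexes. This proves (i).

For (ii), excision and truncation show that $\cC_0$ is generated by the irreducible objects $i_{b!}\pi$, with $b\in B(G)$ arbitrary. By \ref{reps}(3), it is generated as a thick subcategory by the objects
$$J=i_{b!}\mathrm{Ind}_P\,\sigma$$
with parameter $\phi$. Here $\sigma$ is essentially square-integrable on a Levi subgroup $M$ of $G_b$. These representations are killed by $f$, since the Bernstein centre acts on them by scalars. We show that $J=0$ in $\cP$, unless $b$ is basic and $M=G_b$.

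Outside that case, ${}^LM$ is a proper Levi subgroup of ${}^LG$, and its central torus $\widehat A=Z(\widehat M)^{\Gamma,\circ}$ is nontrivial. By \ref{hecke} and Corollary \ref{allparam}, we can write
$$\phi(w)=\psi_M^{ss}(w)|w|^{\lambda/2},$$
where $\psi_M$ is a bounded parameter for $M$ and $\lambda\in\mathrm{Lie}\,\widehat A$ is real. If $\lambda=0$, then $\psi_M$ is conjugate to $\psi$ by Lemma \ref{unique}. This is impossible, because $\widehat A$ centralizes $\psi_M$. So $\lambda\neq0$. As $h-\lambda$ lies in the derived Lie algebra of $\widehat M$,
$$\langle h,\lambda\rangle=\langle\lambda,\lambda\rangle\neq0 .$$

Twist $\sigma$ by unramified characters in the direction $\lambda$. This gives a flat deformation $\widetilde J$ of $J$ over $\Lambda[[t]]$. By Lemma \ref{morse}(iii), $f$ acts on $\widetilde J$ by $t$ times a unit. Hence $J=B*\widetilde J$ as a $B$-module, and
$$\RHom_0(J,J)=\RHom(\widetilde J,J).$$
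The right side is bounded, because smooth representations of $G_b(F)$ have finite global dimension. So $u$ is nilpotent on $J$, and $J=0$ in $\cP$.

Thus $\Pi_\psi$ generates $\cP$. By \ref{reps}(2) and \ref{hyper}(1), $\RHom_0(\pi,\pi')$ is $\Lambda[u]$ if $\pi=\pi'$, and is zero otherwise. The finite direct sums of the $\pi$ and $\pi[1]$ are therefore stable under cones and summands. This proves (ii).

\subsection{Parametrization of the packets}

Say that $\pi,\pi'\in\Pi_\psi$ lie in the same \emph{packet} if $\pi'$ or $\pi'[1]$ is a summand of $U*\pi$ for some $U\in\Rep(S)$. This is an equivalence relation, since the action of $U^*$ is adjoint to that of $U$. It suffices to take the regular representation for $U$, so packets are finite. By Corollary \ref{allparam}, every discrete series lies in a packet.

\begin{thm}\label{main}
Let $\Pi\subset\Pi_\psi$ be a packet. There are a subgroup $S_\Pi\subset S_\psi$, a $2$-cocycle $c$ of $S_\Pi$, and a bijection $\pi\mapsto\rho_\pi$ from $\Pi$ onto the set of irreducible projective representations of $S_\Pi$ with cocycle $c$, with the following properties. For $s\in S_\Pi$, put
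$$\theta_\Pi^s=\sum_{\pi\in\Pi}\overline{\tr\,\rho_\pi(s)}\;\theta_\pi .$$

(i) The ratio $d(\pi)/\dim\rho_\pi$ is constant on $\Pi$.

(ii) The packet has members on every $G_b(F)$. The sum of their characters, with coefficients $\dim\rho_\pi$, is stable. As $b$ varies, these sums agree on stably conjugate elliptic elements, up to the Kottwitz signs. As $\psi$ and $\Pi$ vary, they form a basis of the stable combinations of discrete series of $G_b(F)$.

(iii) The nonzero $\theta^s_\Pi$, with $s$ taken up to conjugacy in $S_\Pi$, form an orthogonal basis of the span of the $\theta_\pi$, $\pi\in\Pi$. On every elliptic stable class, the $\kappa$-component of $\theta^s_\Pi$ vanishes unless $\kappa$ is conjugate to $s$ in $\hG$.

(iv) Let $V$ be a representation of $\hG\rtimes\Gamma$. Let $\pi\in\Pi$ be a representation of $G_b(F)$, and let $\pi'$ be a discrete series of $G_{b'}(F)$, $b'\in H^1(F,G)$. In the Grothendieck group of representations of $W_F$,
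$$\sum_k(-1)^k\,\Ext^k_{G_{b'}(F)}(\pi',\,i_{b'}^*T_Vi_{b!}\pi)=\Hom_{S_\Pi}(\rho_{\pi'},V\otimes\rho_\pi)$$
if $\pi'\in\Pi$, where $W_F$ acts on $V$ through $\psi^{ss}$. If $\pi'\notin\Pi$, the left side is zero.
\end{thm}

We first show that the action of $\Rep(S)$ produces no odd shifts. Let $m_U^+(\pi',\pi)$ and $m^-_U(\pi',\pi)$ be the multiplicities of $\pi'$ and of $\pi'[1]$ in $U*\pi$. The matrices
$$N_U=m_U^++m_U^-,\qquad M_U=m_U^+-m_U^-$$
define two actions of the representation ring of $S$ on $\mathbb C^\Pi$. In both, transposition corresponds to duality.

The basic stalks of $T_Vi_{b!}\pi$ have parameter $\phi$. Every tempered representation with this parameter is a discrete series, by Corollary \ref{allparam} and Lemma \ref{unique}. Properly induced standard modules have zero elliptic character. So $T_V\theta_\pi$ is a combination of the orthonormal functions $\theta_{\pi'}$, $\pi'\in\Pi_\psi$. By \ref{elliptic}(2) and \ref{hyper}(2),
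$$T_V\theta_\pi=\sum_{\pi'\in\Pi}M_V(\pi',\pi)\,\theta_{\pi'}.\eqno(1)$$

Apply the form $\partial$ of Proposition \ref{degree}. The row vector $d=(d(\pi))_{\pi\in\Pi}$ satisfies $d\,M_V=(\dim V)\,d$ for every representation $V$ of $\hG$. The complexified representation ring of $S$ is the algebra of class functions, and $\tr(s\,|\,V_0)=\dim V_0$ only for $s=1$. Hence
$$d\,M_U=(\dim U)\,d\qquad\text{for every }U\in\Rep(S).\eqno(2)$$

Take for $U$ the regular representation. Then $N_U$ is symmetric and $N_U^2=|S|N_U$, so its norm is at most $|S|$. All entries of $d$ are positive, so
$$|S|\,\|d\|^2=d\,M_U\,{}^td\ \leq\ d\,N_U\,{}^td\ \leq\ |S|\,\|d\|^2 .$$
Equality forces $m_U^-=0$. The same then holds for every representation of $S$.

The finite direct sums of members of $\Pi$ thus form an indecomposable semisimple module category over $\Rep(S)$. By Ostrik's classification \cite{Os}, such a category is equivalent to the category of projective representations of a subgroup $S_\Pi$ with a fixed cocycle $c$, on which $\Rep(S)$ acts by restriction and tensor product. This defines $\pi\mapsto\rho_\pi$, and gives an isomorphism, natural in $U$,
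$$\Hom_\cP(\pi',U*\pi)=\Hom_{S_\Pi}(\rho_{\pi'},U\otimes\rho_\pi).\eqno(3)$$

For the regular representation, (3) gives
$$M_U(\pi',\pi)=[S:S_\Pi]\,\dim\rho_{\pi'}\,\dim\rho_\pi .$$
Together with (2), this proves (i).

For (iv), an element $w\in W$ acts on $T_V$ as an automorphism of the vector bundle $V$ on $Z$. Its restriction to $BS$ is the action of $w$ on $V$ defined by the Weil--Deligne pair $(\phi,e)$. By the trace form of \ref{hyper}(2) and by (3), the two sides of (iv) have the same trace at $w$. The nilpotent element $e$ does not affect traces. As $W$ is dense in $W_F/P_0$, this proves the formula. The same argument gives zero if $\pi'\in\Pi_\psi$ lies in another packet. If $\pi'\notin\Pi_\psi$, its semisimple parameter differs from $\phi$, and all the extension groups vanish.

The first assertion of (iii) is the orthogonality of the columns of the table of projective characters. By (1) and (3),
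$$T_V\theta^s_\Pi=\sum_{\pi'}\overline{\tr(s\,|\,V^*\otimes\rho_{\pi'})}\;\theta_{\pi'}=\tr(s\,|\,V)\;\theta^s_\Pi .$$
On a $\kappa$-component, $T_V$ acts by $\tr(\kappa\,|\,V)$. Characters separate the semisimple classes of $\hG$, so the second assertion follows.

In particular $\st\,\theta^1_\Pi=\theta^1_\Pi$, and $\st\,\theta_\Pi^s=0$ for $s\neq1$. So the nonzero function $\theta^1_\Pi$ is constant on the torsors of \ref{elliptic}, and each of these meets every $G_b(F)$. A combination of discrete series characters that is stable on the elliptic set is stable, by Arthur's theorem \cite[Section 6]{Ar}. This gives the first three assertions of (ii).

Conversely, let $\theta$ come from a stable combination of discrete series of $G_b(F)$. Then $\theta$ is the restriction to $G_b(F)$ of $|H^1(F,G)|\,\st\,\theta$. By what we have just seen, $\st\,\theta$ is a combination of the $\theta^1_\Pi$. The sums attached to distinct packets have disjoint supports, so they are independent. This completes the proof.

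\subsection{Return to the classical groups}

The coefficients of the stable characters are left undetermined in \cite{M}. For symplectic and orthogonal groups, Arthur \cite{Book} computes them by a global argument. They can also be read off from Theorem \ref{main}.

\begin{cor}
Suppose that $S_\psi$ is abelian. Then all the members of a packet $\Pi\subset\Pi_\psi$ have the same formal degree, and on each $G_b(F)$ the plain sum of their characters is stable. This applies to every discrete series packet of $Sp_{2n}$ and of $SO_n$, $n\geq3$.
\end{cor}

The irreducible projective representations of a finite abelian group with a given cocycle all have the same dimension. For the groups named, a discrete parameter is a multiplicity-free sum of self-dual representations, so its centralizer is an elementary abelian $2$-group.

\end{document}
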